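\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[mathscr]{eucal}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{notation}[equation]{Notation}
\numberwithin{equation}{section}
\setlist[enumerate]{label={(\roman*)},ref={(\roman*)}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Grp}{\mathscr{G}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Jcal}{\mathcal{J}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Dm}{\mathsf{D}}
\newcommand{\eps}{\varepsilon}
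\newcommand{\sech}{\operatorname{sech}}
\newcommand{\arcosh}{\operatorname{arcosh}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\begin{document}

\title[Self-shrinkers of large entropy]{Closed embedded self-shrinkers of arbitrarily large entropy close to the round sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the entropy of closed embedded self-shrinkers in $\R^{n+1}$ is unbounded, for every $n\ge2$. In fact every positive integer multiple of the round shrinking sphere is a varifold limit of closed connected embedded self-shrinkers, and in $\R^3$ the entropy can be as large as the sixth root of the genus. The proof is by PDE gluing. We start from a rotationally invariant configuration of many sheets over the sphere which satisfies a reflection law along parallels, and join consecutive sheets by rows of catenoidal necks. The same construction stacks the equator of $\Sph^{n+1}$ with any multiplicity.
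\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Brief discussion of the results}

Self-shrinkers are the hypersurfaces $\Sigma\subset\R^{n+1}$ which are critical for the Gaussian area $(4\pi)^{-n/2}\int_\Sigma e^{-|X|^2/4}$. They model the singularities of mean curvature flow. The Gaussian area of a closed self-shrinker equals its entropy $\Ent(\Sigma)$ \cite[Lemma 7.10]{CM}, and is the density of the point at which the flow of $\Sigma$ vanishes.

Closed embedded examples other than the round sphere have been found by ODE methods \cite{Angenent,McGrath,Riedler}, by min-max \cite{Ketover}, by desingularizing the union of the sphere and Angenent's torus \cite{Moller}, and by doubling the sphere \cite{KM2}. In a fixed dimension the entropies of all these examples are bounded. Embedded self-shrinkers of revolution always satisfy an entropy bound \cite{MMM}, and in $\R^3$ the entropy of a closed embedded self-shrinker is at most linear in the genus \cite{DX}. Shao and Zou \cite{SZ} obtained embedded self-shrinkers of large entropy in $\R^3$ by stacking the plane, but these are noncompact and have many ends. To our knowledge it has been open, in every dimension $n\geq2$, whether \emph{closed} embedded self-shrinkers have bounded entropy. In this article we show that they do not, by stacking the round sphere an arbitrary number of times. Stackings of higher multiplicity, and gluing in higher dimensions, are also among the directions proposed by Chu and Stern \cite{CS}.

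Our construction resembles that of Kapouleas and Zou \cite{KZ}. They produce free boundary minimal surfaces next to the unit sphere from a rotationally invariant configuration which rebounds from the sphere, at equal angles, along parallel circles. Each circle is then replaced by $m$ necks under dihedral symmetry, and the obstructions are cancelled by slightly unbalancing the configuration. Here there is no fixed mirror. Instead $N$ sheets rebound from one another, so the configuration can have any multiplicity while staying close to one sphere.

In the first step we find the configurations. They are built from rotationally invariant solutions of the Jacobi equation on $\Sph^n$ with a kink along one parallel. (For $n=2$ this is a pair of circles, and for $n\geq3$ a copy of $\Sph^1\times\Sph^{n-2}$.) We allow $2(N-1)$ unbalancing parameters, and prove that the balancing equations have a solution which survives small errors (Proposition \ref{Pdegree}).

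In the second step we construct the initial surfaces. Consecutive sheets are joined along the parallel by a row of $m$ necks, each modelled on the product of a two-dimensional catenoid and $\Sph^{n-2}$. The waists are much smaller than any power of $1/m$. Up to an explicit obstruction, the mean curvature is small by a power of the waist (Proposition \ref{Pmean}). We can therefore afford to lose powers of $m$ in the analysis which follows, and this lets $N$ grow with $m$.

In the third step we solve the linearized equation approximately, modulo two obstructions for each row (Proposition \ref{Plinear}). In the last step we solve the nonlinear equation modulo the same obstructions and compute them. Consecutive rows attract each other with a force of the same order as the force exerted by the sheets, so both forces have to be found to leading order (Proposition \ref{Pforce}). A degree argument then gives the following.

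\begin{theorem}[Theorem \ref{thm} and Corollary \ref{cor}]
\label{thmA}
For each $n\ge2$ there are $m_0,c>0$ such that for all integers $m\ge m_0$ and $2\le N\le m^{1/5}$ there is a closed connected embedded smooth self-shrinker $\Sigma_{N,m}\subset\R^{n+1}$ with the following properties. It lies within distance $e^{-cm/N^2}$ of the round shrinking sphere $\Sigma_\circ$, and
\[
|\Ent(\Sigma_{N,m})-N\Ent(\Sigma_\circ)|\le e^{-cm/N^2}.
\]
For fixed $N$ it converges as a varifold to $\Sigma_\circ$ with multiplicity $N$ as $m\to\infty$. When $n=2$ its genus is $(N-1)(2m-1)$. In particular, for every large $g$ there is a closed embedded self-shrinker in $\R^3$ of genus at most $g$ and entropy at least $g^{1/6}$.
\end{theorem}

Theorem \ref{thm} also gives closed connected embedded minimal hypersurfaces in the round $\Sph^{n+1}$ converging to the equator with any multiplicity $N\ge2$. Doublings of the equator were constructed in \cite{K2,KM1} for $n=2$ and in \cite{KZ2} for $n=3$.

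Several ideas come from earlier work. The use of singular solutions of the Jacobi equation as sheets is the linearized doubling method of Kapouleas \cite{K2}. Our rotationally invariant solutions are of the type introduced by Kapouleas and McGrath \cite{KM1,KM2}, who treat the case $n=N=2$ of Theorem \ref{thmA}. Correcting obstructions by prescribed unbalancing goes back to Kapouleas; see \cite{K1}. Staggered layers of necks, with waists given by the first eigenvector of a discrete Laplacian, appear in the stackings of \cite{Wiygul,CSW,SZ}. We do not claim that the exponent $1/6$ is sharp, and we do not address stackings without symmetry.

\subsection*{General notation and conventions}

\begin{definition}[Weighted minimality]
\label{DF}
We fix $n\ge2$ and a smooth function $F:\R\to\R$ with
\[
F(0)=F'(0)=0,\qquad n\le V<2n+2,\qquad\text{where } V:=-F''(0).
\]
We regard $F$ as a function of the first coordinate $t$ on $\R\times\Sph^n$, which carries the product metric. For an immersed hypersurface $M$ with unit normal $\nu$ we set $H:=-\dive_M\nu-\langle\nabla F,\nu\rangle$. We call $M$ \emph{$F$-minimal} if $H=0$.
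\end{definition}

The $F$-minimal hypersurfaces are the critical points of $\int_Me^F$, because
\begin{equation}
\label{Efirst}
\int_Me^F\left(\dive_MY+\langle\nabla F,Y\rangle\right)=-\int_Me^FH\langle Y,\nu\rangle
\end{equation}
for vector fields $Y$ vanishing near $\partial M$. The linearization of $H$ under normal displacement is
\begin{equation}
\label{EL}
\Lcal v=\Delta_Mv+\langle\nabla F,\nabla^Mv\rangle+\left(|A|^2+\Ric(\nu,\nu)-\nabla^2F(\nu,\nu)\right)v .
\end{equation}
For a graph $t=u$ with upward normal, and $W=\sqrt{1+|\nabla u|^2}$, we have
\begin{equation}
\label{Egraph}
H=\dive(\nabla u/W)-F'(u)/W .
\end{equation}
Its linearization at $u=0$ is $L:=\Delta_{\Sph^n}+V$.

We have two examples in mind. The conformal map $(t,x)\mapsto\sqrt{2n}\,e^tx$ identifies the Gaussian area with a constant multiple of $\int e^F$, where
\begin{equation}
\label{Eshrink}
F=nt-\tfrac n2(e^{2t}-1),\qquad V=2n .
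\end{equation}
The conformal map $(t,x)\mapsto(x\sech t,\tanh t)$ identifies area in $\Sph^{n+1}$ with $\int e^F$, where $F=-n\log\cosh t$ and $V=n$.

\begin{definition}[Coordinates and symmetries]
We write the points of $\Sph^n\subset\C\times\R^{n-1}$ as
\[
(e^{i\theta}\sech y,\ \omega\tanh y),\qquad y\in[0,\infty],\quad\omega\in\Sph^{n-2},
\]
where $\Sph^0=\{\pm1\}$. We set $z:=y+i\theta$, $a(y):=\sech y$ and $b(y):=\tanh^{n-2}y$. Given $m\geq2$, the group $\Grp$ is generated by $\theta\mapsto-\theta$, by $\theta\mapsto\theta+2\pi/m$, and by $O(n-1)$ acting on $\omega$. ``Invariant'' means $\Grp$-invariant.
\end{definition}

The metric of $\Sph^n$ is $a^2|dz|^2+\tanh^2y\,g_{\Sph^{n-2}}$, and the volume form is $a^2b\,dy\,d\theta\,d\omega$. For invariant $u$,
\begin{equation}
\label{ELcoord}
a^2Lu=u_{yy}+u_{\theta\theta}+(b'/b)\,u_y+Va^2u .
\end{equation}
We use $\partial$ for derivatives in the flat coordinates $(y,\theta)$.

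The lowest eigenvalues of $-\Delta_{\Sph^n}$ are $0$, $n$ and $2n+2$. So $\ker L$ is trivial or consists of the linear functions, and these are orthogonal to all invariant functions. Hence $L$ has an inverse on invariant functions. By standard elliptic theory, and independently of $m$, this inverse is bounded from $L^{2n}$ to $C^1$. It is given by a kernel bounded by $Cd^{2-n}$, or by $C(1+|\log d|)$ if $n=2$, where $d$ is the distance.

\begin{notation}
Throughout, $m$ is as large as needed in terms of $n$ and $F$, and
\[
2\le N\le m^{1/5},\qquad\eps:=m^{-4/5}.
\]
Thus $N/m\leq\eps$ and $(\log m)/m\le\eps$. Positive constants $C,c$, and the constants in $O(\cdot)$, depend only on $n$ and $F$. We write $X\lesssim X'$ if $X\le Cm^CX'$. We fix a smooth even function $\chi:\R\to[0,1]$ with $\chi=1$ on $[-\frac12,\frac12]$ and $\chi=0$ outside $(-1,1)$.
\end{notation}

\section{The Initial Configurations}

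\subsection*{The Rotationally Invariant Solutions}

Functions of $y$ alone in the kernel of $L$ solve
\begin{equation}
\label{Eode}
(b\phi')'+Va^2b\,\phi=0 .
\end{equation}
Let $\phi_-$ be the solution which is smooth on $\Sph^n$ across $\{y=0\}$ and equals $1$ there. Let $\phi_+$ be the solution with the same properties at $\{y=\infty\}$. Then $b\phi_-'\to0$ as $y\to0$, and $b\phi_+'\to0$ as $y\to\infty$.

\begin{lemma}
\label{LJ}
There is an interval $J=(y_-,y_+)$ with $0\le y_-<y_+<\infty$ such that the following hold.
\begin{enumerate}
\item $\phi_->0$ on $[0,y_+)$, $\phi_+>0$ on $(y_-,\infty]$, and $\phi_-(y_+)=\phi_+(y_-)=0$.
\item The function $R:=(\phi_+'/\phi_+-\phi_-'/\phi_-)^{-1}$ is positive on $J$, and is a constant multiple of $b\phi_-\phi_+$.
\item There are $y'<y''$ in $J$ with $R'(y')>0>R'(y'')$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $(n-1)\sech^2y-2\tanh^2y$ is a spherical harmonic with eigenvalue $2n+2$, and it vanishes at exactly one value $y=y_\circ$. So both $\{y<y_\circ\}$ and $\{y>y_\circ\}$ have first Dirichlet eigenvalue $2n+2>V$. By domain monotonicity, $\phi_->0$ on $[0,y_\circ]$ and $\phi_+>0$ on $[y_\circ,\infty]$.

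As long as $\phi_-$ stays positive, $b\phi_-'$ is negative and decreasing by \eqref{Eode}. Since $\int^\infty dy/b=\infty$, it follows that $\phi_-$ has a first zero $y_+>y_\circ$. If $n\ge3$, then $\int_0dy/b=\infty$, and the same argument gives a last zero $y_-\in(0,y_\circ)$ of $\phi_+$. If $n=2$, the hemisphere $\{y>0\}$ has first Dirichlet eigenvalue $2$. So $\phi_+$ has a last zero $y_-\in(0,y_\circ)$ when $V>2$. When $V=2$ we have $\phi_+=\tanh y$, and we take $y_-=0$. This proves (i).

The same monotonicity gives $\phi_-'<0<\phi_+'$ on $J$. Also $b(\phi_-\phi_+'-\phi_-'\phi_+)$ is constant. This proves (ii). So $R$ tends to $0$ at both ends of $J$, and (iii) follows.
\end{proof}

We fix a compact interval $J'\subset J$ containing $[y',y'']$ in its interior. For $y_*\in J'$ define
\[
G(y,y_*):=R(y_*)\,\frac{\phi_-(y)}{\phi_-(y_*)}\quad(y\le y_*),\qquad
G(y,y_*):=R(y_*)\,\frac{\phi_+(y)}{\phi_+(y_*)}\quad(y\ge y_*).
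\]
Then $a^2LG(\cdot,y_*)=\delta(y-y_*)$. Moreover $c\le G\le C$, and $G$ is Lipschitz in $y_*$ uniformly in $y$. By Lemma \ref{LJ}(ii), the one-sided slopes of $G(\cdot,y_*)$ at $y_*$ are $S(y_*)\pm\frac12$, where
\begin{equation}
\label{ES}
2S:=R'-R\,b'/b .
\end{equation}
For $n=2$ the condition $R'(y_*)=0$ says that the two slopes are opposite. This is the equal angle law of \cite{KZ}. For $n\ge3$ it is the same law corrected by the weight $b$.

\subsection*{Balancing}

For $q\in\R^{N-1}$ we set $q_0=q_N=0$ and $(\Dm q)_j:=2q_j-q_{j-1}-q_{j+1}$. The lowest eigenvalue of $\Dm$ and its eigenvector are
\[
\mu:=4\sin^2\frac{\pi}{2N}\in\left[\frac4{N^2},\frac{\pi^2}{N^2}\right],\qquad
q^\circ_j:=\sin\frac{\pi j}N\geq\frac2N,\qquad|q^\circ|^2=\frac N2 .
\]
Here $|\cdot|$ is the Euclidean norm. All other eigenvalues of $\Dm$ are at least $3\mu$.

\begin{definition}[The parameters]
\label{Dpar}
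Let $\Xi$ be the compact convex set of all $\xi=(\ell,p,\bar y,\eta)$ with
\[
|\ell|\le\tfrac12,\qquad p\in(q^\circ)^\perp\subset\R^{N-1},\quad|p|\le1/N,\qquad\bar y\in[y',y''],\qquad\eta\in[-1,1]^{N-2}.
\]
Given $\xi\in\Xi$ and $1\le j\le N-1$ we define
\begin{gather*}
q:=q^\circ+p,\qquad\lambda:=\tfrac12(1+\ell)\,\mu R(\bar y),\qquad\tau:=e^{-\lambda m},\qquad\tau_j:=q_j\tau,\\
y_j:=\bar y+\frac{\eta_1+\dots+\eta_{j-1}}m,\qquad z_j:=y_j+\frac{i\pi j}m .
\end{gather*}
\end{definition}

The necks of the $j$th row will have waist $\tau_j$ and will be centered at $z_j+2\pi i\Z/m$. Note that $1/N\le q_j\le2$, that $c/N^2\le\lambda\le C$, and that $y_j=\bar y+O(\eps)$ lies in $J'$. In particular
\begin{equation}
\label{Etau}
e^{-Cm}\le\tau\le e^{-cm/N^2}\le e^{-cm^{3/5}} ,
\end{equation}
so any positive power of $\tau$ absorbs the losses hidden in $\lesssim$.

\begin{definition}[The balancing equations]
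\label{Dbal}
Let $\Theta_j:=q_jq_{j+1}\tanh(\eta_j/2)$ for $1\le j\le N-2$, and $\Theta_0=\Theta_{N-1}:=0$. For $1\le j\le N-1$ define
\begin{align*}
\Mcal_j&:=R(\bar y)(\Dm q)_j-2\lambda q_j,\\
\Fcal_j&:=q_j\left[R'(\bar y)(\Dm q)_j-(b'/b)(\bar y)\,\Mcal_j\right]+\Theta_j-\Theta_{j-1}.
\end{align*}
\end{definition}

We will see that $\Mcal_j$ measures the vertical mismatch at the $j$th row and $\Fcal_j$ the horizontal force on it. The terms $\Theta_j$ are the attraction between consecutive rows.

\begin{prop}[Stable solvability]
\label{Pdegree}
Let $K>0$, and let $m$ be large in terms of $n$, $F$ and $K$. If $(\widehat\Mcal,\widehat\Fcal):\Xi\to\R^{2(N-1)}$ is continuous and each of its components is within $K\eps$ of the corresponding component of $(\Mcal,\Fcal)$, then it has a zero.
\end{prop}

\begin{proof}
We first show that a point at which all $|\Mcal_j|,|\Fcal_j|\le K\eps$ lies in the interior of $\Xi$. We have
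\begin{equation}
\label{EM}
\Mcal=R(\bar y)\left[(\Dm-\mu)p-\mu\ell\,(q^\circ+p)\right],
\end{equation}
and $\Dm-\mu-\mu\ell\ge\mu$ on $(q^\circ)^\perp$. Taking the components of \eqref{EM} along $q^\circ$ and orthogonal to it gives
\[
|\ell|\le CKN^2\eps,\qquad|p|\le CKN^{5/2}\eps .
\]
Since $N^{7/2}\eps\le m^{-1/10}$, we get $|\ell|<\frac12$ and $|p|<1/N$. Next let
\begin{equation}
\label{Esums}
\mathcal{S}_j:=\sum_{i\le j}\Fcal_i=\Theta_j+\sum_{i\le j}q_i\left[R'(\bar y)(\Dm q)_i-(b'/b)(\bar y)\,\Mcal_i\right]=O(KN\eps).
\end{equation}
Take $j=N-1$ and use $\langle\Dm q,q\rangle\ge\mu N/2\ge2/N$. This gives $|R'(\bar y)|\le CKN^2\eps$, so $\bar y\ne y',y''$. By the definition of $\Mcal_i$ we have $(\Dm q)_i=O(N^{-2})$. So \eqref{Esums} now gives $\Theta_j=O(KN\eps)$, and hence $\tanh(\eta_j/2)=O(KN^3\eps)$. Thus $|\eta_j|<1$.

By the linear homotopy, $(\widehat\Mcal,\widehat\Fcal)$ therefore either has a zero on $\partial\Xi$ or has the same degree as $(\Mcal,\Fcal)$. Up to sign, the latter is the degree of $(\Mcal,\mathcal{S})$. Consider the linear homotopy from $(\Mcal,\mathcal{S})$ to
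\[
\Big(R(\bar y)\left[(\Dm-\mu)p-\mu\ell q^\circ\right],\ \big(q_j^\circ q_{j+1}^\circ\tanh(\eta_j/2)\big)_{j\le N-2},\ \mu|q^\circ|^2R'(\bar y)\Big).
\]
At a zero of this homotopy the first block gives $\ell=0$ and $p=0$. The last component then gives $R'(\bar y)=0$, and the middle block gives $\eta=0$. So there are no zeros on $\partial\Xi$. After we drop the positive factor $R(\bar y)$, the final map is a product of a linear isomorphism, odd increasing functions, and a function which changes sign. Its degree is $\pm1$.
\end{proof}

\section{The Initial Surfaces}

In this section and the next we fix $\xi\in\Xi$. All estimates are uniform in $\xi$.

\subsection*{The Singular Solutions}

For $w\in\C$ let
\[
\Phi(w):=\log|2\sinh(w/2)|-\tfrac12|\re w|=\log\big|1-e^{-|\re w|+i\im w}\big| .
\]
Then $\Phi\le\log2$, $\Phi$ decays exponentially in $|\re w|$, and
\[
(\partial_y^2+\partial_\theta^2)\,\Phi(m(z-z_j))=2\pi\sum_{k}\delta_{z_j+2\pi ik/m}-m\,\delta(y-y_j).
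\]
Fix a smooth function $\kappa(y)\geq0$ with compact support in $(0,\infty)$ which equals $1$ near $J'$. Set
\[
B_j(y):=\kappa(y)\sqrt{b(y_j)/b(y)},\qquad\rho_j:=a(y_j)\min_{k\in\Z}|z-z_j-2\pi ik/m| .
\]

\begin{lemma}
\label{LGamma}
There is an invariant function
\begin{equation}
\label{EGamma}
\Gamma_j=m\,G(y,y_j)+B_j(y)\,\Phi(m(z-z_j))+\Psi_j,\qquad\norm{\Psi_j}_{C^1(\Sph^n)}\le C,
\end{equation}
which satisfies $L\Gamma_j=0$ on $\{\rho_j>0\}$. On $\{|y-y_j|\le2/m\}$ we have
\begin{equation}
\label{EGammaloc}
\Gamma_j=mR(y_j)+mS(y_j)(y-y_j)+\log|2\sinh(m(z-z_j)/2)|+\Omega_j,
\end{equation}
where $\Omega_j$ is continuous, $|\Omega_j|\le C$, and $|\partial\Omega_j|\le C(1+|\log m\rho_j|)$.
\end{lemma}

\begin{proof}
By \eqref{ELcoord}, $a^2L(b^{-1/2}U)=b^{-1/2}(U_{yy}+U_{\theta\theta}+Q(y)U)$ for a function $Q$ which is smooth on $(0,\infty)$. Apply $a^2L$ to the first two terms of \eqref{EGamma}. The measures on $\{y=y_j\}$ cancel. What remains is the sum of the point masses and an invariant function, supported in the support of $\kappa$ and bounded by $C(1+|\Phi(m(z-z_j))|)$. This function is bounded in $L^{2n}(\Sph^n)$ independently of $m$. We remove it by applying $L^{-1}$, which defines $\Psi_j$.

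For \eqref{EGammaloc} we have
\[
\Omega_j=m\left[G(y,y_j)-R(y_j)-S(y_j)(y-y_j)-\tfrac12|y-y_j|\right]+(B_j-1)\,\Phi(m(z-z_j))+\Psi_j .
\]
The bracket vanishes at $y_j$ and has derivative $O(|y-y_j|)$. In the region considered, $|B_j-1|\le C\rho_j$, and the function $\Phi(m(z-z_j))$ is $O(1+|\log m\rho_j|)$ with derivative $O(1/\rho_j)$. The estimates follow.
\end{proof}

\begin{definition}
For $1\le j\le N$ let $\varphi_j:=\tau_{j-1}\Gamma_{j-1}-\tau_j\Gamma_j$. Here and below, terms belonging to the nonexistent rows $0$ and $N$ are omitted. For $1\le j\le N-1$ define $t_j$ and $d_j$ by
\[
t_j+d_j:=\lim_{z\to z_j}\Big(\varphi_{j+1}-\tau_j\log\frac{2\rho_j}{\tau_j}\Big),\qquad
t_j-d_j:=\lim_{z\to z_j}\Big(\varphi_j+\tau_j\log\frac{2\rho_j}{\tau_j}\Big).
\]
\end{definition}

\begin{lemma}[The sheets near a row]
\label{Lsheets}
Write $\zeta:=z-z_j$.
\begin{enumerate}
\item $|t_j|+|d_j|=O(\tau m)$, and $2d_j=\tau m\,(\Mcal_j+O(\eps))$.
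\item On $\{|\zeta|\le1/m\}$ we have
\[
\varphi_{j+1}=\tau_j\log|\zeta|+h^++\Omega^+,\qquad\varphi_j=-\tau_j\log|\zeta|+h^-+\Omega^- .
\]
Here $h^\pm$ are harmonic in $\zeta$, $|\partial h^\pm|\le C\tau m$, $|\partial\Omega^\pm|\le C\tau(1+|\log(m|\zeta|)|)$, and
\begin{equation}
\label{Eh}
q_j\,\partial_y(h^+-h^-)(0)=\tau m\left[q_jS(y_j)(\Dm q)_j+\tfrac12(\Theta_j-\Theta_{j-1})\right].
\end{equation}
\item Where $\rho_j\ge\tau_j$ and $|\zeta|\le1/2m$, the functions
\[
\varphi_{j+1}-t_j-d_j-\tau_j\log(2\rho_j/\tau_j)\qquad\text{and}\qquad\varphi_j-t_j+d_j+\tau_j\log(2\rho_j/\tau_j)
\]
have $k$th derivatives of size $O(\tau m\rho_j^{1-k})$, for $0\le k\le5$.
\end{enumerate}
\end{lemma}

\begin{proof}
The rows $j\pm1$ are offset from the row $j$ by $\pi/m$ in $\theta$. So \eqref{EGammaloc} gives
\[
\lim_{z\to z_j}(\Gamma_j-\log\rho_j)=mR(\bar y)+O(m\eps),\qquad\Gamma_{j\pm1}(z_j)=mR(\bar y)+O(m\eps).
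\]
Also $\tau_j\log(2/\tau_j)=\tau q_j\lambda m+O(\tau)$. Since $\varphi_{j+1}-\varphi_j=2\tau_j\Gamma_j-\tau_{j-1}\Gamma_{j-1}-\tau_{j+1}\Gamma_{j+1}$, part (i) follows.

For (ii), define the following functions, which are harmonic on $\{|\zeta|<2/m\}$:
\begin{align*}
k_0&:=mS(y_j)\re\zeta+\log\left|2\sinh(m\zeta/2)/\zeta\right|,\\
k_\pm&:=mS(y_j)\re\zeta+\log\left|2\cosh\big(m(\zeta+y_j-y_{j\pm1})/2\big)\right| .
\end{align*}
Let $h^+:=\tau_jk_0-\tau_{j+1}k_+$ and $h^-:=\tau_{j-1}k_--\tau_jk_0$. The estimates follow from \eqref{EGammaloc}, because $S(y_{j\pm1})=S(y_j)+O(1/m)$. At $\zeta=0$ we have
\[
\partial_yk_0=mS(y_j),\quad\partial_yk_+=mS(y_j)-\tfrac m2\tanh(\eta_j/2),\quad\partial_yk_-=mS(y_j)+\tfrac m2\tanh(\eta_{j-1}/2),
\]
and this gives \eqref{Eh}.

For $k=0$, part (iii) follows by integrating the bounds in (ii) from $\zeta=0$, since $|\log(m|\zeta|)|\le Cm$ when $\rho_j\geq\tau_j/2$. Applying $L$ to either function in (iii) gives a function which is smooth on the scale $\rho_j$ and has size $O(\tau m+\tau/\rho_j)$. Interior estimates on that scale give the bounds for $k\ge1$.
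\end{proof}

\subsection*{The Construction of the Initial Surfaces}

Let $r:=\tau^{2/3}$. Let $\chi_j$ be the invariant function which equals $\chi(m|z-z_j|)$ near $z_j$, that is, $\chi_j:=\chi(m\rho_j/a(y_j))$. The supports of $\chi_j$ and $\chi_{j\pm1}$ are disjoint. We remove the mismatch by setting
\[
u_j:=\varphi_j-d_{j-1}\chi_{j-1}+d_j\chi_j .
\]

\begin{definition}[The initial surfaces]
\label{Dini}
The function $U_j$ is defined on $\{\rho_{j-1}\ge\tau_{j-1},\ \rho_j\ge\tau_j\}\subset\Sph^n$. It equals $u_j$, except that on $\{\tau_j\le\rho_j\le8r\}$, for each $1\le j\le N-1$, we set
\begin{align*}
U_{j+1}&:=\chi(\rho_j/8r)\left(t_j+\tau_j\arcosh(\rho_j/\tau_j)\right)+(1-\chi(\rho_j/8r))\,u_{j+1},\\
U_j&:=\chi(\rho_j/8r)\left(t_j-\tau_j\arcosh(\rho_j/\tau_j)\right)+(1-\chi(\rho_j/8r))\,u_j .
\end{align*}
The \emph{$j$th sheet} is the graph of $U_j$. The \emph{initial surface} $M=M[\xi]$ is obtained by joining the sheets $j$ and $j+1$ along $\{\rho_j=\tau_j\}$, for every $j$. The \emph{$j$th neck region} is the part $\{\rho_j\le4r\}$ of these two sheets.
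\end{definition}

Thus $M$ is a closed connected smooth immersed invariant hypersurface. Modulo $\Grp$, the $j$th neck region is parametrized by $(\sigma,\vartheta,\omega)$, where
\[
t=t_j+\tau_j\sigma,\qquad a(y_j)(z-z_j)=\tau_j\cosh\sigma\,e^{i\vartheta}.
\]
It is a piece of a catenoid in the coordinates, times $\Sph^{n-2}$. Invariant functions on it are the functions of $(\sigma,\vartheta)$ which are even in $\vartheta$. We choose the unit normal $\nu$ so that $(-1)^j\langle\nu,\partial_t\rangle\ge0$ on the $j$th sheet.

\begin{definition}[Norms]
On the $j$th sheet let $\rho:=\min\{\rho_{j-1},\rho_j,1/m\}$. For $x\in M$ let $\norm{v}_{k,x}$ be the $C^{k,1/2}$ norm of $v$ on the intrinsic ball of radius $c\rho(x)$ about $x$, computed in the metric rescaled by $\rho(x)^{-2}$. We set
\[
\norm v:=\sup_x\norm v_{2,x},\qquad\norm f_*:=\sup_x\rho(x)^2\norm f_{0,x}.
\]
\end{definition}

By \eqref{EGamma}, Lemma \ref{Lsheets}(i) and interior estimates,
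\begin{equation}
\label{EU}
\rho^k|\nabla^kU_j|\le C\tau m\qquad\text{where }\rho\ge4\tau,\quad0\le k\le5 .
\end{equation}
Together with the catenoidal form of the necks, this shows that the rescaled balls have uniformly bounded geometry. Note also that $\rho\ge\tau/N$.

\begin{definition}[The substitute kernel]
For $1\le j\le N-1$ we define two invariant functions on $M$. The function $K_j$ equals $L\chi_j$ on the sheets $j$ and $j+1$ and vanishes on the others. The function $K_j'$ equals $\rho^{-2}\chi(\sigma)\cos\vartheta$ on the $j$th neck region and vanishes elsewhere.
\end{definition}

\subsection*{The Mean Curvature}

\begin{prop}
\label{Pmean}
On $M$ we have $H=\sum_j(-1)^jd_jK_j+E$, where $\norm E_*\lesssim\tau^{4/3}$.
\end{prop}

\begin{proof}
On the neck regions the catenoid is minimal for the flat coordinate metric, and its curvature is $O(1/\rho)$. The true metric on the $(t,z)$ space differs from the flat one by a smooth factor $1+O(\rho)$ in the $z$ directions. The weight and the directions of $\Sph^{n-2}$ contribute bounded terms. Hence $H=O(1)$ in the rescaled H\"older norms, and $\rho^2H=O(r^2)=O(\tau^{4/3})$.

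On $\{4r\le\rho\le8r\}$, Lemma \ref{Lsheets}(iii) shows that $U_j$ differs from the catenoidal graph by $O(\tau mr+\tau^3/r^2)=O(m\tau^{5/3})$, together with its rescaled derivatives. So the same bound for $\rho^2H$ holds there. On $\{\rho\le8r\}$ we also have $\rho^2d_jK_j=O(\tau mr^2)$.

On the rest of the $j$th sheet, \eqref{Egraph} and \eqref{EU} give
\[
\rho^2\left|(-1)^jH-Lu_j\right|\le C\rho^2\left(|\nabla u_j|^2|\nabla^2u_j|+|u_j||\nabla u_j|^2+u_j^2\right)\lesssim\tau^3/r^2=\tau^{5/3},
\]
and likewise for the H\"older seminorms. Finally $Lu_j=d_jL\chi_j-d_{j-1}L\chi_{j-1}$ there.
\end{proof}

\section{The Linearized Equation}

We solve first on the catenoid and then on the sphere, and combine the solutions on $M$.

\subsection*{The linearized equation on the catenoid}

On the cylinder $\R\times\Sph^1$ let $\Jcal:=\partial_\sigma^2+\partial_\vartheta^2+2\sech^2\sigma$.

\begin{lemma}
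\label{Lcat}
Let $s\ge2$. Let $f\in C^{0,1/2}(\R\times\Sph^1)$ be even in $\vartheta$ and supported in $\{|\sigma|\le s\}$. Then there are $\beta\in\R$ and a function $v$, even in $\vartheta$, which depend linearly on $f$, do not depend on $s$, and satisfy
\[
\Jcal v=f+\beta\,\chi(\sigma)\cos\vartheta,\qquad|\beta|+\norm v_{C^{2,1/2}(\{|\sigma|\le s\})}\le Cs^2\norm f_{C^{0,1/2}} .
\]
\end{lemma}

\begin{proof}
For the $\vartheta$-average of $f$ we solve the ODE with zero Cauchy data at $\sigma=0$. The fundamental solutions $\tanh\sigma$ and $1-\sigma\tanh\sigma$ have Wronskian $-1$. So this solution is bounded by $Cs^2\sup|f|$ on $\{|\sigma|\le s+1\}$.

The operator $-\partial_\sigma^2-2\sech^2\sigma$ on $L^2(\R)$ has spectrum $\{-1\}\cup[0,\infty)$, with eigenfunction $\sech\sigma$. Consider the $L^2$ functions which are even in $\vartheta$ and have zero $\vartheta$-average. On them the kernel of $\Jcal$ is spanned by $\sech\sigma\cos\vartheta$, and $-\Jcal\ge1$ on its orthogonal complement. Choose $\beta$ so that the remaining part of the right-hand side is orthogonal to the kernel, and solve in the complement. Both $|\beta|$ and the $L^2$ norm of this solution are at most $Cs^{1/2}\sup|f|$. Local Schauder estimates finish the proof.
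\end{proof}

\subsection*{The linearized equation globally on the initial surfaces}

Let $r_1:=\tau^{5/6}$. We compare $\Lcal$ with the two model operators, in the operator norm from rescaled $C^{2,1/2}$ to rescaled $C^{0,1/2}$. By \eqref{EL}, and the description of the necks in the proof of Proposition \ref{Pmean},
\begin{equation}
\label{Ecomp1}
\rho^2\Lcal-\Jcal=O(r)\qquad\text{on invariant functions on the neck regions.}
\end{equation}
On $\{\rho\ge r_1\}$ we identify each sheet with a subset of $\Sph^n$. By \eqref{EU}, the rescaled coefficients of $\Lcal$ and $L$ differ by terms quadratic in $\tau m/\rho$ and by $O(\tau m)$. Hence
\begin{equation}
\label{Ecomp2}
\|\rho^2(\Lcal-L)\|\lesssim\tau^{1/3}\qquad\text{on }\{\rho\ge r_1\}.
\end{equation}

\begin{prop}
\label{Plinear}
There is a linear map $\Rcal:f\mapsto(v,\alpha,\beta)$, from invariant $C^{0,1/2}$ functions on $M$ to triples consisting of an invariant $C^{2,1/2}$ function and two vectors in $\R^{N-1}$, such that
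\[
\norm v+|\alpha|+|\beta|\lesssim\norm f_*
\]
and such that $\Ecal f:=\Lcal v-f-\sum_j(\alpha_jK_j+\beta_jK_j')$ satisfies $\norm{\Ecal f}_*\lesssim\tau^{1/6}\norm f_*$.
\end{prop}

\begin{proof}
We may assume $\norm f_*=1$.

\emph{Step 1: the necks.} On the $j$th neck region we have $|\sigma|\le Cm$. Apply Lemma \ref{Lcat} to $\chi(\rho/4r)\rho^2f$, obtaining $v_j$ and $\beta_j$. Let $v'$ equal $\chi(\rho/2r)v_j$ on the $j$th neck region and vanish off the neck regions. Let
\[
f':=f+\sum_j\beta_jK_j'-\rho^{-2}\Jcal v' .
\]
Then $f'=0$ on $\{\rho\le r\}$ and $\norm{v'}+|\beta|+\norm{f'}_*\lesssim1$. By \eqref{Ecomp1},
\begin{equation}
\label{Estep1}
\Big\|\Lcal v'+f'-f-\sum_j\beta_jK_j'\Big\|_*\lesssim r .
\end{equation}

\emph{Step 2: the sheets.} Regard the restriction of $f'$ to the $j$th sheet as an invariant function on $\Sph^n$, extended by zero. Let $w_j$ be its image under $L^{-1}$. For $\delta\le1/m$, the integral of the absolute value of the kernel of $L^{-1}$ over a component of $\{\rho_i\le\delta\}$ is at most $C\delta^2|\log\delta|$. Indeed, integrating first over $\Sph^{n-2}$ leaves a logarithmic kernel on a disc. There are $O(m)$ components and $O(m)$ dyadic scales between $r$ and $1/m$, and $|f'|\lesssim\rho^{-2}$. So $\sup|w_j|\lesssim1$.

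Schauder estimates give the same bound in the rescaled $C^{2,1/2}$ norms on $\{\rho\ge r/2\}$. For $i=j-1,j$ we have $Lw_j=0$ on $\{\rho_i\le r\}$. Hence
\begin{equation}
\label{Ew}
|\nabla^kw_j|\lesssim r^{-k}\qquad\text{on }\{\rho_i\le r/2\},\quad0\le k\le3 .
\end{equation}

\emph{Step 3: extension across the necks.} Set
\[
\alpha_j:=-\tfrac12\left(w_{j+1}(z_j)+w_j(z_j)\right),\qquad\gamma_j:=\tfrac12\left(w_{j+1}(z_j)-w_j(z_j)\right).
\]
On the $j$th sheet let $w:=w_j+\alpha_{j-1}\chi_{j-1}+\alpha_j\chi_j$, so that $Lw=f'+\sum_i\alpha_iK_i$. At $z_j$ the function $w$ takes the value $\gamma_j$ on the sheet $j+1$ and the value $-\gamma_j$ on the sheet $j$. Define $v'':=w$ off the neck regions. On the $j$th neck region define
\[
v'':=\chi(\rho/2r_1)\,\gamma_j\tanh\sigma+(1-\chi(\rho/2r_1))\,w .
\]
Then $\norm{v''}+|\alpha|\lesssim1$. We claim that
\begin{equation}
\label{Estep3}
\Big\|\Lcal v''-f'-\sum_j\alpha_jK_j\Big\|_*\lesssim\tau^{1/6}.
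\end{equation}
On $\{\rho\ge2r_1\}$ this follows from \eqref{Ecomp2}. On $\{\rho\le2r_1\}$ we have $f'=0$ and $\rho^2K_j=O(r_1^2)$. On $\{\rho\le r_1\}$ the claim follows from \eqref{Ecomp1} and $\Jcal\tanh\sigma=0$. On $\{r_1\le\rho\le2r_1\}$, both $w$ and $\gamma_j\tanh\sigma$ are close to the same constant $\pm\gamma_j$ in the rescaled $C^{2,1/2}$ norm. The errors are $\lesssim r_1/r=\tau^{1/6}$, by \eqref{Ew}, and $\lesssim\tau^2/r_1^2=\tau^{1/3}$ respectively. By \eqref{Ecomp2} we also have $\rho^2\Lcal1\lesssim\tau^{1/3}$ there. This proves the claim.

We set $v:=v'+v''$ and add \eqref{Estep1} and \eqref{Estep3}.
\end{proof}

\section{The Main Results}

\subsection*{The nonlinear equation}

For a small function $v$ on $M$, let $M_v$ be the normal exponential graph of $v$ in the product metric. Let $H_v$ be its weighted mean curvature, pulled back to $M$.

\begin{prop}
\label{Pnonlinear}
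For each $\xi\in\Xi$ there are an invariant $v\in C^{2,1/2}(M[\xi])$ and $\alpha,\beta\in\R^{N-1}$, depending continuously on $\xi$ (in $C^2$ in the case of $v$), such that $\norm v+|\alpha|+|\beta|\le\tau^{5/4}$ and
\begin{equation}
\label{EHv}
H_v=\sum_j\left((-1)^jd_j+\alpha_j\right)K_j+\sum_j\beta_jK_j' .
\end{equation}
\end{prop}

\begin{proof}
Write $H_v=H+\Lcal v+\mathcal{Q}(v)$. On each rescaled ball, $\rho(x)H_v$ is a smooth function of the $2$-jet of $v/\rho(x)$, with uniform bounds. Since $\rho\ge\tau/N$, it follows that
\[
\norm{\mathcal{Q}(v)-\mathcal{Q}(\tilde v)}_*\lesssim\tau^{-1}\left(\norm v+\norm{\tilde v}\right)\norm{v-\tilde v}\qquad\text{if }\norm v,\norm{\tilde v}\le\tau^{5/4}.
\]
Let $(v,\alpha,\beta)=\Rcal f$. By Propositions \ref{Pmean} and \ref{Plinear}, equation \eqref{EHv} is equivalent to
\[
f=-E-\Ecal f-\mathcal{Q}(v).
\]
Consider the right-hand side on the ball $\{\norm f_*\le\tau^{13/10}\}$. Its norm is $\lesssim\tau^{4/3}$ and its Lipschitz constant is $\lesssim\tau^{1/6}$. By \eqref{Etau} it is a contraction of this ball. Its fixed point satisfies $\norm f_*\lesssim\tau^{4/3}$, which gives the estimate.

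For continuity, let $\xi_k\to\xi$ with $m$ and $N$ fixed. Identify $M[\xi_k]$ with $M[\xi]$ by equivariant diffeomorphisms, so that the immersions converge smoothly. The fixed points $f_k$ are bounded in $C^{0,1/2}$, so a subsequence converges uniformly to some $f$ with $\norm f_*\lesssim\tau^{4/3}$. The map $\Rcal$ is composed of cutoffs, point evaluations, and fixed solution operators on $\R\times\Sph^1$ and $\Sph^n$. Hence $\Rcal f_k\to\Rcal f$, with the functions converging in $C^2$. So $f$ is a fixed point for $\xi$, and uniqueness gives the convergence of the whole sequence.
\end{proof}

\subsection*{The horizontal forces}

We detect $\beta_j$ by the first variation along a divergence-free vector field. This choice removes the contribution of the flat part of the sheets. Fix $j$ and write $\zeta=z-z_j$, $a_j=a(y_j)$ and $b_j=b(y_j)$. On $\{|\zeta|\le1/2m\}$ define
\[
\psi:=\chi(4m|\zeta|)\im\zeta,\qquad Y^\circ:=\psi_\theta\,\partial_y-\psi_y\,\partial_\theta,\qquad Y:=\frac{a_j^2b_j}{a^2b}\,Y^\circ .
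\]
Then $Y$ is divergence free on $\Sph^n$, and we regard it as a field on $\R\times\Sph^n$ independent of $t$. It is supported in $\{|\zeta|\le1/4m\}$. On $\{|\zeta|\le1/8m\}$ we have $Y^\circ=\partial_y$.

Let $v$ be as in Proposition \ref{Pnonlinear}. Let $M_v^j$ be the part of $M_v$ parametrized by the points of the sheets $j$ and $j+1$ with $|\zeta|\le1/2m$. Since $\langle\nabla F,Y\rangle=0$ and $\dive_{M_v}Y=-\langle\nabla_\nu Y,\nu\rangle$, the formula \eqref{Efirst} gives
\begin{equation}
\label{EI}
I_j:=\int_{M_v^j}e^F\langle\nabla_\nu Y,\nu\rangle=\int_{M_v^j}e^FH_v\langle Y,\nu\rangle .
\end{equation}

\begin{prop}
\label{Pforce}
$I_j=-\pi\,|\Sph^{n-2}|\,b_j\,\tau^2m\,\left(\Fcal_j+O(\eps)\right)$.
\end{prop}

\begin{proof}
The integrand $\langle\nabla_\nu Y,\nu\rangle$ is a quadratic form in the component of $\nu$ tangent to $\Sph^n$. On $M$ this component has length $\lesssim\tau/\rho$. In passing from $M$ to $M_v$, this component and $\nabla Y$ change by $\lesssim\norm v/\rho$, and the weighted area element changes by the same relative amount. Since $\int_M\rho^{-2}\lesssim1$, the integral changes by $\lesssim\tau^{9/4}$. We may therefore take $v=0$. The region $\{\rho_j\le2\tau_j\}$ then contributes $O(\tau^2)$.

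What remains consists of two graphs over $\mathcal{A}:=\{2\tau_j/a_j\le|\zeta|\le1/4m\}$. Their heights are $U^+:=U_{j+1}$ and $U^-:=U_j$. We have $\chi_j=1$ on $\mathcal{A}$, so Lemma \ref{Lsheets} and Definition \ref{Dini} give
\begin{equation}
\label{EdU}
\partial U^\pm=\pm\tau_j\,\partial\log|\zeta|+O\left(\tau_j^3|\zeta|^{-3}+\tau m\right)\qquad\text{on }\mathcal{A}.
\end{equation}
For a function $u$ let $T(u):=\partial u\otimes\partial u-\frac12|\partial u|^2\,\mathrm{Id}$. The metric in the $z$ directions is $a^2|dz|^2$, and $\partial_\alpha Y^\alpha=-Y(\log(a^2b))$. So the graph of $U=U^\pm$ contributes $|\Sph^{n-2}|$ times
\[
\int_{\mathcal{A}}\frac{e^{F(U)}}{W}\;b\left[\partial Y:T(U)-\tfrac12\,Y(\log b)\,|\partial U|^2\right]dy\,d\theta ,
\]
where the colon denotes contraction of matrices. Here $e^{F(U)}/W=1+O(\tau_j^2|\zeta|^{-2}+\tau^2m^2)$, and replacing this factor by $1$ costs $O(\tau^2)$. We split the remaining integral into three terms.

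First, by \eqref{EdU} and $\log(1/m\tau_j)=\lambda m+O(\log m)$,
\[
-\tfrac12\int_{\mathcal{A}}b\,Y(\log b)\,|\partial U|^2=-\pi\,b'(y_j)\,\tau_j^2\lambda m+O(\tau^2\log m).
\]

Second, let $Z:=b\,\partial Y-b_j\,\partial Y^\circ$. It is bounded, and $Z=Z(0)+O(|\zeta|)$ on $\{|\zeta|\le1/8m\}$. The tensor $T(\log|\zeta|)$ has zero average on each circle about the origin. Together with \eqref{EdU} this gives $\int_{\mathcal{A}}Z:T(U)=O(\tau^2)$.

Third, $\partial Y^\circ$ is $O(m)$ and is supported in $\{1/8m\le|\zeta|\le1/4m\}$. On this annulus, Lemma \ref{Lsheets}(ii) lets us replace $U^\pm$ by the harmonic function $u^\pm:=\pm\tau_j\log|\zeta|+h^\pm$, at a cost of $O(\tau^2)$. The tensor $T(u^\pm)$ is divergence free for $\zeta\neq0$. We integrate by parts outside a small circle and let its radius tend to zero. Only the cross terms survive, and we obtain
\[
\int\partial Y^\circ:T(u^\pm)=-\lim_{\delta\to0}\int_{|\zeta|=\delta}T(u^\pm)\Big(\frac{\zeta}{|\zeta|},\partial_y\Big)=\mp2\pi\tau_j\,\partial_yh^\pm(0).
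\]

Adding the contributions of the two graphs gives
\[
\frac{I_j}{|\Sph^{n-2}|}=-2\pi b_j\tau_j\left[\partial_y(h^+-h^-)(0)+\tau_j\lambda m\,(b'/b)(y_j)\right]+O(\tau^2\log m).
\]
By \eqref{Eh} and $y_j=\bar y+O(\eps)$, the right-hand side equals
\[
-\pi b_j\tau^2m\Big(q_j\left[2S(\bar y)(\Dm q)_j+2\lambda q_j(b'/b)(\bar y)\right]+\Theta_j-\Theta_{j-1}+O(\eps)\Big).
\]
By \eqref{ES} the square bracket equals $R'(\bar y)(\Dm q)_j-(b'/b)(\bar y)\Mcal_j$. This is the assertion.
\end{proof}

\subsection*{The main theorem}

\begin{theorem}
\label{thm}
Let $n$ and $F$ be as in Definition \ref{DF}. There are $m_0,c>0$ such that for all integers $m\ge m_0$ and $2\le N\le m^{1/5}$ there is a closed connected embedded smooth $\Grp$-invariant $F$-minimal hypersurface $\mathbf{M}_{N,m}\subset\R\times\Sph^n$ with
\[
\sup_{\mathbf{M}_{N,m}}|t|\le e^{-cm/N^2},\qquad\Big|\int_{\mathbf{M}_{N,m}}e^F-N|\Sph^n|\Big|\le e^{-cm/N^2}.
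\]
For fixed $N$ it converges as a varifold to $\{0\}\times\Sph^n$ with multiplicity $N$ as $m\to\infty$. If $n=2$, its genus is $(N-1)(2m-1)$.
\end{theorem}

\begin{proof}
\emph{Minimality.} With $v,\alpha,\beta$ as in Proposition \ref{Pnonlinear}, define continuous functions on $\Xi$ by
\[
\widehat\Mcal_j:=\frac{2\left(d_j+(-1)^j\alpha_j\right)}{\tau m},\qquad\widehat\Fcal_j:=-\frac{I_j}{\pi|\Sph^{n-2}|\,b(y_j)\,\tau^2m}.
\]
By Lemma \ref{Lsheets}(i) and Proposition \ref{Pforce} they equal $\Mcal_j+O(\eps)$ and $\Fcal_j+O(\eps)$. By Proposition \ref{Pdegree} they all vanish at some $\xi\in\Xi$, which we now fix.

The first sum in \eqref{EHv} then vanishes. So \eqref{EI} becomes
\[
0=\beta_j\int_{M_v^j}e^FK_j'\,\langle Y,\nu\rangle .
\]
On the support of $K_j'$ we have $\langle Y,\nu\rangle=\pm a(y_j)\sech\sigma\cos\vartheta+o(1)$ as $m\to\infty$, with a fixed sign. Hence the integral is nonzero and $\beta_j=0$. Thus $\mathbf{M}_{N,m}:=M_v$ is $F$-minimal, and it is smooth by elliptic regularity.

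\emph{Embeddedness.} At our $\xi$ we have $|d_j|\le\tau^{5/4}$ and $\Mcal_j=O(\eps)$. Since $\lambda q_j\ge cN^{-3}\ge cm^{-3/5}$, we obtain
\begin{equation}
\label{Epos}
(\Dm q)_j\ge cm^{-3/5}.
\end{equation}
Extend $U_j$ and $U_{j+1}$ over $\{\rho_j<\tau_j\}$ by the constant $t_j$, for every $j$. Each $U_j$ is then continuous on $\Sph^n$, and oscillates by $O(\tau)$ on balls of radius $\tau/m$. We claim that $U_{j+1}\ge U_j$ everywhere, and that
\begin{equation}
\label{Egap}
U_{j+1}-U_j\ge c\,\tau m^{2/5}\qquad\text{on }\{\rho_j\ge4r\}.
\end{equation}
On $\{\rho_j\le4r\}$ the first assertion is clear.

Let $\widehat\Gamma_i$ be given by \eqref{EGamma} with $\Phi$ replaced by $\max\{\Phi,\log(m\tau_i)\}$. By Lemma \ref{Lsheets} and Definition \ref{Dini},
\[
U_j=\tau_{j-1}\widehat\Gamma_{j-1}-\tau_j\widehat\Gamma_j+O(\tau)\qquad\text{on }\Sph^n .
\]
We have $\widehat\Gamma_{j\pm1}\le mG(y,y_j)+C$ everywhere, because $\Phi\le\log2$ and $G$ is Lipschitz in its second variable. On $\{\rho_j\ge a(y_j)/2m\}$ we also have $\widehat\Gamma_j\ge mG(y,y_j)-C$. On this set, therefore,
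\[
U_{j+1}-U_j\ge\tau m\,(\Dm q)_j\,G(y,y_j)-C\tau ,
\]
and \eqref{Egap} follows from \eqref{Epos} and $G\ge c$. On $\{4r\le\rho_j\le a(y_j)/2m\}$, Lemma \ref{Lsheets}(iii) gives
\[
U_{j+1}-U_j=2\tau_j\log(2\rho_j/\tau_j)+O(\tau)\ge\tfrac23\,\tau q_j\lambda m-C\tau ,
\]
and \eqref{Egap} follows again. This proves the claim.

The sets $\{\rho_j\le5r\}$ and $\{\rho_{j+1}\le5r\}$ are disjoint. So \eqref{Egap} shows that two points of $M$ at ambient distance less than $\tau/m$ lie either on the same sheet, or on the catenoid joining two consecutive sheets. In both cases their intrinsic distance is at most $C$ times their ambient distance. Now suppose that two points of $M$ have the same image in $M_v$. Their ambient distance is at most $2\tau^{5/4}$, so they lie in one rescaled ball. On that ball the parametrization of $M_v$ is $C^1$-close to that of $M$, and is injective. Hence $M_v$ is embedded.

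\emph{The remaining assertions.} By \eqref{EU} and the form of the necks, $|t|\le C\tau m$ on $M_v$. The part $\{\rho\le8r\}$ has area $\lesssim r^2$. Elsewhere the sheets have slope $\lesssim\tau^{1/3}$. Passing from $M$ to $M_v$ changes the tangent planes and the area element by $\lesssim\tau^{1/4}$. In view of \eqref{Etau}, this gives the two estimates and the varifold convergence.

If $n=2$, each row consists of $2m$ necks, because $\Sph^0$ has two points. So $M$ consists of $N$ spheres joined by $2m(N-1)$ necks, and its genus is $2m(N-1)-(N-1)$.
\end{proof}

\begin{cor}
\label{cor}
Theorem \ref{thmA} holds. Moreover, for all $n\ge2$ and $N\ge2$, the equator of $\Sph^{n+1}$ with multiplicity $N$ is a varifold limit of closed connected embedded minimal hypersurfaces.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm} with $F$ as in \eqref{Eshrink}, and let $\Sigma_{N,m}$ be the image of $\mathbf{M}_{N,m}$ under $(t,x)\mapsto\sqrt{2n}\,e^tx$. It is a closed connected embedded self-shrinker. Its entropy equals its Gaussian area \cite[Lemma 7.10]{CM}, so
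\[
\Ent(\Sigma_{N,m})=\frac{\Ent(\Sigma_\circ)}{|\Sph^n|}\int_{\mathbf{M}_{N,m}}e^F .
\]
The estimates of Theorem \ref{thmA} follow after decreasing $c$.

If $n=2$, then $\Ent(\Sigma_\circ)=4/e$. Given a large $g$, take $N=\lfloor(g/2)^{1/6}\rfloor$ and $m=N^5$. The genus is less than $2N^6\le g$. The entropy is at least $4N/e-1$, which exceeds $g^{1/6}$ because $4/e>2^{1/6}$.

For the last assertion apply Theorem \ref{thm} with $F=-n\log\cosh t$.
\end{proof}

\end{document}
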